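\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{{\mathbf P}}
\def\one{{\mathbf 1}}
\def\ii{{\mathrm i}}
\def\rim{{\rm rim}}
\def\wt{{\rm wt}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}

\title[Multi-time distributions for lower rows]{Multi-time distributions for the lower rows of the RSK shape and the lower Airy lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the joint distribution, at arbitrary space-time points, of the $k$th row of the
Robinson-Schensted-Knuth shape of a matrix with independent geometric entries.
At time-like points such formulae were known only for the first row.
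The answer is a contour integral of a Fredholm determinant whose kernel does not depend on $k$,
and it applies equally to two push-block dynamics.
In the scaling limit it gives the space-time law of each Airy line in the directed landscape.
\end{abstract}

\keywords{Airy line ensemble, directed landscape, Fredholm determinant, Gelfand-Tsetlin pattern,
intertwining, multi-time distribution, Robinson-Schensted-Knuth correspondence.}
\subjclass[2020]{Primary: 60K35; Secondary: 05E05, 60B20, 60J10.}

\maketitle

\section{Introduction}
The Robinson-Schensted-Knuth (RSK) correspondence attaches a partition $\lambda(m,n)$ to each
$m\times n$ corner of an array of independent geometric random variables.
Along a {\em space-like} path, on which $m$ increases while $n$ decreases, these partitions form
a determinantal process \cite{Jo03,OR}. This describes all of their rows at once and leads to
the Airy line ensemble \cite{PS}.
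The description does not extend to {\em time-like} points, where $m$ and $n$ both increase.

For the first row, which is a last-passage time, the time-like problem has been solved.
Johansson \cite{Jo17,Jo19} found the two-time distribution.
The multi-time distribution was found by Johansson and Rahman \cite{JR21} and, building on \cite{BL},
by Liu \cite{Liu}; see \cite{JR22} for inhomogeneous parameters.
These works rely on the fact that the first row evolves autonomously, as a particle system with
an explicit transition kernel. A lower row is driven by the rows above it, and to our knowledge
not even its two-time distribution has been found, either before or after the scaling limit.
There is a similar gap for the growth models of Borodin and Ferrari \cite{BF}, whose correlation
functions are known along space-like paths; see the discussion in \cite{FF}.

We determine the multi-time distribution of every row, and of every line in the scaling limit.
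Our formula also allows the row to change from one observation to the next, provided that its index does not increase.
The main point is that the $k$th row becomes a Markov chain once $k-1$ boundary values of the
rows above it are adjoined. We prove this through an {\em intertwining}.
The resulting chains, one for each $k$, all act in the same way on a family of determinants.

Section~\ref{sec:main} defines three growth rules and states the results.
The intertwining is the subject of Section~\ref{sec:rim}, and Section~\ref{sec:det} turns it
into a formula with a finite determinant. In Section~\ref{sec:fredholm} we pass to a Fredholm
determinant and take limits.

\section{Growing partitions in the quadrant; main results}
\label{sec:main}
Let $a_1,a_2,\ldots$ and $b_1,b_2,\ldots$ be parameters in $(0,1)$, and let
$\bigl(\xi(m,n);m,n\ge1\bigr)$ be independent with
$\PP(\xi(m,n)=v)=(1-a_mb_n)(a_mb_n)^v$ for $v\ge0$.
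For partitions we write $\mu\prec\lambda$ if $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots$.
We construct random partitions $\lambda(m,n)$ recursively, starting from $\lambda(m,n)=\emptyset$ for $mn=0$.
At the site $(m,n)$ we abbreviate $q=a_mb_n$ and
\begin{gather*}
\mu=\lambda(m-1,n-1),\quad \alpha=\lambda(m-1,n),\quad \beta=\lambda(m,n-1),\quad \nu=\lambda(m,n),\\
L_j=\max(\alpha_j,\beta_j),\qquad U_j=\min(\alpha_j,\beta_j).
\end{gather*}
Inductively $\mu\prec\alpha$ and $\mu\prec\beta$, which means that $\mu_j\in[L_{j+1},U_j]$ for $j\ge1$.
We always set
\[
\nu_1=L_1+\xi(m,n),
\]
and we choose $\nu_{j+1}\in[L_{j+1},U_j]$ for $j\ge1$ by one of three rules.
This ensures that $\alpha\prec\nu$ and $\beta\prec\nu$. Any additional randomness is independent of $\xi$
and independent for different $(m,n,j)$.

\medskip
{\bf CASE A: Row insertion.} We set
\[
\nu_{j+1}=L_{j+1}+U_j-\mu_j.
\]
This is the local form of the RSK correspondence \cite{Kr}, so $\lambda(m,n)$ is the RSK shape of
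$\bigl(\xi(i,j);i\le m,j\le n\bigr)$. By Greene's theorem \cite{Gr}, the sum of its first $k$ parts is the largest
weight of $k$ disjoint up-right paths in this matrix. The rows are also the layers of the multilayer
polynuclear growth model \cite{Jo03,PS}.

\medskip
{\bf CASE B: Conditioned jumps.} We sample $\nu_{j+1}$ from $[L_{j+1},U_j]$ with probabilities
proportional to $q^{\nu_{j+1}}$. This is the sequential update with geometric jumps of
Borodin and Ferrari \cite{BF}; see also \cite{Bo}.

\medskip
{\bf CASE C: Blocked jumps.} With $\xi_j(m,n)$ an independent copy of $\xi(m,n)$, we set
\[
\nu_{j+1}=\min\bigl(L_{j+1}+\xi_j(m,n),\,\mu_j\bigr).
\]
This is the geometric dynamics of Warren and Windridge \cite{WW}, a discrete analogue of the
interlacing Brownian motions of \cite{Wa}.

\medskip
Both of our results are stated in terms of one kernel. It is built from functions $f_1,\ldots,f_p$,
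disjoint oriented contours $\gamma_0,\ldots,\gamma_p,\Gamma_1,\ldots,\Gamma_p$, and nonzero complex numbers
$\theta_1,\ldots,\theta_p$. Let $\Sigma=\bigcup_{r=1}^p(\Gamma_r\cup\gamma_r)$, and suppose that
$w'\in\Gamma_s\cup\gamma_s$ with $s\ge1$. For $w\in\Gamma_r$ we put
\[
K(w,w')=(1-\theta_r)\left[\frac1{2\pi\ii}\int_{\gamma_0}
\frac{f_r(w)\,d\zeta}{f_s(\zeta)(\zeta-w)(w'-\zeta)}
-\frac{\one(r>s)f_r(w)}{f_s(w)(w'-w)}\right],
\]
and for $w\in\gamma_r$ with $r\ge1$ we put
\[
K(w,w')=(\theta_r^{-1}-1)\,\frac{\one(r<s)f_r(w)}{f_s(w)(w'-w)}.
\]
The Fredholm determinant is
\[
\det(I-K)=\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{\Sigma^l}\det\{K(w_i,w_j)\}\prod_{i=1}^l\frac{dw_i}{2\pi\ii},
\]
and we define
\begin{equation}
\label{eq:F}
\cF(k_1,\ldots,k_p)=\oint\cdots\oint\det(I-K)\prod_{r=1}^p\frac{d\theta_r}{2\pi\ii\,\theta_r^{k_r}(1-\theta_r)}.
\end{equation}
Here and below, each $\theta$-integral is taken anticlockwise over $|\theta|=1/2$.

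\begin{theorem}
\label{thm:finite}
Consider integers $1\le m_1\le\cdots\le m_p$ and $k_1\ge\cdots\ge k_p\ge1$, and any integers
$n_r\ge k_r$ and $h_r\ge-n_r$. In each of the cases A, B and C,
\begin{equation}
\label{eq:main}
\PP\bigl(\lambda_{k_r}(m_r,n_r)-k_r<h_r\text{ for }r=1,\ldots,p\bigr)=\cF(k_1,\ldots,k_p),
\end{equation}
where
\[
f_r(z)=z^{-h_r}\,\frac{\prod_{j=1}^{n_r}(1-b_j/z)}{\prod_{i=1}^{m_r}(1-a_iz)}.
\]
The contours $\gamma_p,\ldots,\gamma_0,\Gamma_p,\ldots,\Gamma_1$ are circles in the unit disc, each strictly
inside the next. The points $b_j$ with $j\le\max_r n_r$ lie inside $\gamma_p$, and the origin lies between
$\gamma_0$ and $\Gamma_p$. The $\gamma_r$ run clockwise and the $\Gamma_r$ anticlockwise.
\end{theorem}

The choice $k_1=\cdots=k_p=k$ gives all finite-dimensional distributions of the field
$\bigl(\lambda_k(m,n);m,n\ge1\bigr)$. In particular, this field has the same law in the three cases.
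Other choices give, for $m\le m'$, the joint law of $\bigl(\lambda_j(m,n);j\ge k\bigr)$ and
$\bigl(\lambda_j(m',n');j\le k\bigr)$.

We do not treat indices that increase with time, and the theorem would be false without the ordering of the $k_r$.
Indeed, if all $a_ib_j$ equal $q$, the event $\lambda_1(1,1)=\lambda_2(2,2)=0$ has probability
$(1-q)(1-q^2)$ in case A and $1-q$ in case C.

Our second result concerns the directed landscape $\cL$ of \cite{DOV}.
Following Dauvergne and Zhang \cite{DZ}, let $\cL(0^k,0;x^k,t)$ be the largest total length of $k$ paths
from position $0$ at time $0$ to position $x$ at time $t$ that are disjoint except at their ends.
Define $\cA_k$ by
\[
\cA_1(x,t)+\cdots+\cA_k(x,t)=\cL(0^k,0;x^k,t).
\]
These functions are continuous, and for fixed $t$ they form a rescaled parabolic Airy line ensemble \cite{DZ}.
The lower lines carry geometric information. For instance, $\cA_2=\cA_1$ exactly at those points which are joined
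to the origin by two disjoint geodesics; see \cite{DP,DZ}.

\begin{theorem}
\label{thm:limit}
Let $0<t_1<\cdots<t_p$ and $k_1\ge\cdots\ge k_p\ge1$, and let $x_r,h_r\in\mathbf R$. Then
\[
\PP\bigl(\cA_{k_r}(x_r,t_r)\le h_r\text{ for }r=1,\ldots,p\bigr)=\cF(k_1,\ldots,k_p),
\]
where
\[
f_r(w)=\exp\bigl(t_rw^3/3+x_rw^2-h_rw\bigr).
\]
The contours $\gamma_p,\ldots,\gamma_0,\Gamma_p,\ldots,\Gamma_1$ are vertical lines, listed from left to right.
The $\gamma_r$ run downwards in $\operatorname{Re}w<-\varkappa$ and the $\Gamma_r$ run upwards in
$\operatorname{Re}w>\varkappa$, where
$\varkappa=\max_{0\le s<r\le p}|x_r-x_s|/(t_r-t_s)$ and $x_0=t_0=0$.
All integrals and series converge absolutely.
\end{theorem}

The one-point laws have no atoms, so the left-hand side is continuous in the points $(x_r,t_r)$.
Coinciding times are therefore obtained as limits, and the theorem determines the law of the
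whole field $\cA_k$ for every $k$.

\section{The rim of a pattern and its intertwining}
\label{sec:rim}
Our argument uses one property that the three rules have in common. With $\alpha$ and $\beta$ fixed, write
$\kappa_j(u,v)$ for the probability that $\nu_{j+1}=v$ when $\mu_j=u$. Then
\begin{equation}
\label{eq:balance}
\sum_{u=L_{j+1}}^{U_j}q^{U_j-u}\kappa_j(u,v)=q^{v-L_{j+1}}\,\one(L_{j+1}\le v\le U_j).
\end{equation}
This is immediate in cases A and B. In case C, for $v$ in the interval, the term $u=v$ contributes
$q^{v-L_{j+1}}q^{U_j-v}$ and the terms $u>v$ contribute $q^{v-L_{j+1}}(1-q^{U_j-v})$.

Fix integers $1\le k\le N$. A {\em $k$-pattern} is a sequence $T=(T^1,\ldots,T^N)$ of partitions with at most
$k$ parts such that $\emptyset=T^0\prec T^1\prec\cdots\prec T^N$. Note that $T^n_j=0$ for $j>n$.
The $N$-patterns are the usual Gelfand-Tsetlin patterns.
Keeping the first $k$ parts of $\lambda(m,1),\ldots,\lambda(m,N)$ gives a $k$-pattern $X^k(m)$.
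The rule for the first $k$ parts of $\nu$ involves only the first $k$ parts of $\mu$, $\alpha$ and $\beta$.
Hence $X^k$ is a Markov chain relative to the filtration of $X^N$, and we write $R_m$ for its transition
matrix from time $m-1$ to time $m$.

We define the {\em rim} of a $k$-pattern by
\[
\rim(T)=\bigl(T_k^k,T_k^{k+1},\ldots,T_k^N,T_{k-1}^N,\ldots,T_1^N\bigr).
\]
It belongs to $W=\{y\in\mathbf Z^N;0\le y_1\le\cdots\le y_N\}$, and its $i$th entry is a part of
$T^{\ell(i)}$, where $\ell(i)=\min(i+k-1,N)$. We also set
\[
\wt(T)=\prod_{n=1}^Nb_n^{T^n_k+\|T^n\|-\|T^{n-1}\|},\qquad
\Lambda(y,T)=\wt(T)\,\one(\rim(T)=y),
\]
where $\|\lambda\|=\lambda_1+\cdots+\lambda_{k-1}$ omits the $k$th part.
Let $d=N-k+1$, and put $c_i=1/b_{i+k-1}$ for $i\le d$ and $c_i=0$ for $i>d$. For $y,y'\in W$ we define
\begin{equation}
\label{eq:Q}
Q_m(y,y')=\prod_{n=1}^N(1-a_mb_n)\prod_{i=1}^N\one(y_i\le y_i')\,a_m^{y_i'-y_i}\,(c_i/a_m)^{(y'_{i-1}-y_i)_+},
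\end{equation}
with the conventions $y_0'=0$ and $0^0=1$.

\begin{proposition}
\label{prop:intertwining}
In each of the cases A, B and C we have $\Lambda R_m=Q_m\Lambda$.
\end{proposition}
\begin{proof}
All partitions in this proof have at most $k$ parts. We first consider a single site, with $a=a_m$,
$b=b_n$ and $q=ab$. The conditional law of the first $k$ parts of $\nu$ is
\[
P(\nu|\mu,\alpha,\beta)=(1-q)q^{\nu_1-L_1}\one(\nu_1\ge L_1)\prod_{j<k}\kappa_j(\mu_j,\nu_{j+1}).
\]
We claim that for $0\le u\le\alpha_k$,
\begin{multline}
\label{eq:local}
\sum_{\mu;\ \mu_k=u}\one(\mu\prec\alpha,\ \mu\prec\beta)\,b^{\|\alpha\|-\|\mu\|}a^{\|\beta\|-\|\mu\|}P(\nu|\mu,\alpha,\beta)\\
=\one(u\le\beta_k,\ \alpha\prec\nu,\ \beta\prec\nu)\,(1-q)q^{\nu_k-L_k}\,a^{\|\nu\|-\|\alpha\|}b^{\|\nu\|-\|\beta\|}.
\end{multline}
Both sides vanish if $u>\beta_k$. Otherwise the $\mu_j$ with $j<k$ range independently over $[L_{j+1},U_j]$.
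By \eqref{eq:balance}, the sum then vanishes unless $\alpha\prec\nu$ and $\beta\prec\nu$, in which case
it equals $(1-q)b^{\|\alpha\|}a^{\|\beta\|}q^e$ with
\[
e=\nu_1-L_1+\sum_{j<k}(\nu_{j+1}-L_{j+1}-U_j)=\nu_k-L_k+\|\nu\|-\|\alpha\|-\|\beta\|.
\]
Here we used $L_j+U_j=\alpha_j+\beta_j$. This proves \eqref{eq:local}.

Now fix $y\in W$ and a $k$-pattern $T'$ with rim $y'$. We have to sum $\wt(T)R_m(T,T')$ over the patterns
with rim $y$, where $R_m(T,T')=\prod_nP(T'^n|T^{n-1},T^n,T'^{n-1})$.
The rim fixes $T^N$ and all the numbers $u_n=T^n_k$. Write $u'_n=T'^n_k$.
We sum over $T^{n-1}$ for $n=1,\ldots,N$ in turn, using \eqref{eq:local} with
$(\mu,\alpha,\beta,\nu)=(T^{n-1},T^n,T'^{n-1},T'^n)$.
For $n=1$ the only term is $\mu=\emptyset$. Each application produces the factor
$\one(T^n\prec T'^n)a^{\|T'^n\|-\|T^n\|}$ which the next one requires. The result is
\begin{multline*}
\one(T^N\prec T'^N)\,a^{\|T'^N\|-\|T^N\|}\\
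\times\prod_{n=1}^N\one(u_n\le u_n')(1-ab_n)(ab_n)^{u_n'-\max(u_n,u'_{n-1})}\,b_n^{u_n+\|T'^n\|-\|T'^{n-1}\|}.
\end{multline*}
We have $\max(u_n,u_{n-1}')=u_n+(u'_{n-1}-u_n)_+$, and $u_n=u_n'=0$ for $n<k$.
Moreover, $T^N\prec T'^N$ says that $y_d\le y_d'$ and that $y'_{i-1}\le y_i\le y_i'$ for $i>d$.
The display therefore equals $Q_m(y,y')\wt(T')$.
\end{proof}

\section{Determinantal measures on patterns}
\label{sec:det}
We next introduce a family of complex measures on patterns. We show that its linear span is preserved by
three operations: a step of the dynamics, the deletion of the $k$th row, and a constraint on that row. Set
\[
A_m(z)=\prod_{i=1}^m(1-a_iz),\qquad E_n(z)=\prod_{j=1}^n(1-z/b_j),
\]
and write $[z^v]$ for the coefficient of $z^v$. Given a row vector $\phi=(\phi_1,\ldots,\phi_N)$ of power series in $z$,
we define
\[
\rho_i(v)=[z^{v+i-1}]\,E_{\ell(i)}\phi,\qquad D[\phi](y)=\rho_1(y_1)\wedge\cdots\wedge\rho_N(y_N).
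\]
The exterior product of $N$ row vectors is identified with their determinant. The measures in question are
\[
M_k[\phi](T)=\wt(T)\,D[\phi](\rim(T)),
\]
so that $M_k[\phi]=D[\phi]\Lambda$. For $k=1$, the next proposition is a form of the determinantal transition kernel
of last-passage percolation, found by Johansson \cite{Jo10} for equal parameters and by
Dieker and Warren \cite{DW} for unequal ones.

\begin{proposition}
\label{prop:step}
We have $M_k[\phi]R_m=\prod_{n=1}^N(1-a_mb_n)\;M_k[\phi/(1-a_mz)]$.
\end{proposition}
\begin{proof}
Write $a=a_m$, fix $y'\in W$, and let $\pi_i(y_i)$ be the $i$th factor of the second product in \eqref{eq:Q}.
Let $\sigma_i(v)$ be the analogue of $\rho_i(v)$ for $\phi/(1-az)$.
By Proposition~\ref{prop:intertwining}, it suffices to prove that
\begin{equation}
\label{eq:step}
\sum_{y\in W}\bigwedge_{j=1}^N\pi_j(y_j)\rho_j(y_j)=\bigwedge_{j=1}^N\sigma_j(y_j').
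\end{equation}
Since $E_{\ell(i+1)}=(1-c_{i+1}z)E_{\ell(i)}$, we have
\begin{equation}
\label{eq:rows}
\rho_i(v)=\sigma_i(v)-a\sigma_i(v-1),\qquad \sigma_i(v)=c_{i+1}\sigma_i(v-1)+\sigma_{i+1}(v-1).
\end{equation}
Put $\omega_0(v)=1$ and
\[
\omega_i(v)=\bigwedge_{j=1}^ic_{j+1}^{(y_j'-v)_+}\,\sigma_j\bigl(\min(y_j',v)\bigr).
\]
The products $\omega_{i-1}(v)$ and $\omega_{i-1}(v-1)$ differ only in the factors with $y_j'\ge v$, and these $j$ form a
final segment of $\{1,\ldots,i-1\}$. Applying the second identity in \eqref{eq:rows} to them in decreasing order
shows that
\[
\omega_{i-1}(v)\wedge\sigma_i(v-1)=\omega_{i-1}(v-1)\wedge\sigma_i(v-1).
\]
Together with the first identity in \eqref{eq:rows}, this gives the telescoping sum
\begin{equation}
\label{eq:telescope}
\sum_{u=0}^va^{-u}\,\omega_{i-1}(u)\wedge\rho_i(u)=a^{-v}\,\omega_{i-1}(v)\wedge\sigma_i(v).
\end{equation}
There is no term from the lower limit, because it would contain the factor $\sigma_1(-1)=0$.

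We now show by induction on $i$ that, for $v\ge0$,
\[
(c_{i+1}/a)^{(y_i'-v)_+}\sum_{0\le y_1\le\cdots\le y_i\le v}\ \bigwedge_{j=1}^i\pi_j(y_j)\rho_j(y_j)=\omega_i(v).
\]
This is trivial for $i=0$. For $i\ge1$, let $v'=\min(v,y_i')$. By the induction hypothesis and \eqref{eq:telescope},
the sum equals
\[
\sum_{u=0}^{v'}a^{y_i'-u}\,\omega_{i-1}(u)\wedge\rho_i(u)=a^{(y_i'-v)_+}\,\omega_{i-1}(v')\wedge\sigma_i(v').
\]
As $y'$ is nondecreasing, $\omega_{i-1}(v')=\omega_{i-1}(v)$, and the induction is complete.
Taking $i=N$ and $v=y_N'$ yields \eqref{eq:step}.
\end{proof}

We record what this says about the rim. Let $H(y)=\sum_T\Lambda(y,T)$. This finite sum is positive, since
$T^n_j=y_{n-j+1}$ for $j\le\min(n,k)$ defines a pattern with rim $y$.

\begin{corollary}
The process $\rim(X^k(m))$ is a Markov chain on $W$ in its own filtration. Its transition kernel from time $m$
to time $m'$ is
\[
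\frac{H(y')}{H(y)}\prod_{n=1}^N\frac{A_{m'}(b_n)}{A_m(b_n)}\;
\det\left\{[z^{y_i'-y_j+i-j}]\,\frac{E_{\ell(i)}A_m}{E_{\ell(j)}A_{m'}}\right\}.
\]
\end{corollary}
\begin{proof}
The zero pattern is the only one with rim $0$. Proposition~\ref{prop:intertwining} and the criterion of
Rogers and Pitman \cite{RP} therefore give the Markov property, with one-step kernel $Q_m(y,y')H(y')/H(y)$.
By \eqref{eq:step}, it remains to check that $D[\phi](y')=\one(y'=y)$ for $\phi_j=z^{y_j+j-1}/E_{\ell(j)}$.
If $y_i'<y_i$, the entries in rows $1,\ldots,i$ and columns $i,\ldots,N$ vanish.
If $y_i'>y_i$, those in rows $i,\ldots,N$ and columns $1,\ldots,i$ vanish, by counting degrees.
In both cases the determinant is zero. If $y'=y$, the matrix is unitriangular.
\end{proof}

This kernel interpolates between the last-passage kernel of \cite{DW,Jo10} at $k=1$ and the kernel of
non-colliding geometric walks \cite{OC} at $k=N$. We turn to the other two operations.

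\begin{proposition}
\label{prop:delete}
For $k\ge2$, the image of $M_k[\phi]$ under deletion of the $k$th parts is $M_{k-1}[\phi]$.
\end{proposition}
\begin{proof}
Let $T'$ be a $(k-1)$-pattern with rim $y'$. The $k$-patterns $T$ that extend it correspond, through their rims,
to the $y\in W$ with $y_i\le y_i'$ for $i\le d$ and $y_i=y_i'$ for $i>d$. They satisfy
$\wt(T)=\wt(T')\prod_{i\le d}c_i^{y_i'-y_i}$.
Let $\rho_i'$ be the analogue of $\rho_i$ with $k-1$ in place of $k$. Then $\rho_i=\rho_i'$ for $i>d$, while
$\rho_i(v)=\rho_i'(v)-c_i\rho'_i(v-1)$ for $i\le d$. Hence, for $i\le d$ and with $y_0=0$,
\[
\sum_{y_i=y_{i-1}}^{y_i'}c_i^{y_i'-y_i}\rho_i(y_i)=\rho_i'(y_i')-c_i^{y_i'-y_{i-1}+1}\rho_i'(y_{i-1}-1).
\]
The vector $\rho_i'(y_{i-1}-1)$ equals $\rho_{i-1}(y_{i-1})$ if $i\ge2$ and zero if $i=1$, so it does not contribute to the
determinant. Summing over $y_d,y_{d-1},\ldots,y_1$ in this order proves the claim.
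\end{proof}

The auxiliary variable $\theta$ in the next proposition was introduced for the first row by Johansson \cite{Jo19};
see also \cite{JR21}.

\begin{proposition}
\label{prop:constraint}
Let $k\le n\le N$ and $h\ge-n$. Define $\phi^\theta$ by requiring that $E_n\phi^\theta$ arises from $E_n\phi$
on multiplying all coefficients of degree at least $h+n$ by $\theta$. Then
\[
\one(T^n_k-k<h)\,M_k[\phi](T)=\oint M_k[\phi^\theta](T)\,\frac{d\theta}{2\pi\ii\,\theta^{N-n+k}(1-\theta)}.
\]
\end{proposition}
\begin{proof}
Let $y=\rim(T)$ and $i_0=n-k+1$, so that $\ell(i_0)=n$. Put $e=y_{i_0}+i_0-1=T_k^n-k+n$.
For $i\le i_0$ the ratio $E_{\ell(i)}/E_n$ is a power series, so $\rho_i(y_i)$ involves only coefficients of $E_n\phi$ of
degree at most $e$. For $i\ge i_0$ the ratio is a polynomial of degree at most $i-i_0$, so $\rho_i(y_i)$ involves only
coefficients of degree at least $e$.

Now $D[\phi^\theta](y)$ is a polynomial in $\theta$ with value $D[\phi](y)$ at $\theta=1$.
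If $e<h+n$, its first $i_0$ rows do not depend on $\theta$, and its degree is at most $N-i_0=N-n+k-1$.
If $e\ge h+n$, each of the rows $i_0,\ldots,N$ carries a factor $\theta$, and it is divisible by $\theta^{N-n+k}$.
The integral returns the sum of the coefficients of degree less than $N-n+k$.
\end{proof}

We return to the setting of Theorem~\ref{thm:finite} and take $N=\max_rn_r$.
Both sides of \eqref{eq:main} are continuous in $b_1,\ldots,b_N$, so in proving it we assume that these points are distinct.
For a meromorphic function $\varphi$, let $\Pi_0\varphi$ be its principal part at $0$, and let $\Pi_b\varphi$ be the sum of its
principal parts at $b_1,\ldots,b_N$. Let $V$ be the span of the functions $1/(z-b_j)$, $j\le N$. We define operators
\[
\chi_r\varphi=\varphi-(1-\theta_r)f_r^{-1}(1-\Pi_0)(f_r\varphi).
\]

\begin{corollary}
\label{cor:finite}
The left-hand side of \eqref{eq:main} equals
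\[
\oint\cdots\oint\det\bigl(\Pi_b\chi_p\cdots\chi_1|_V\bigr)\prod_{r=1}^p\frac{d\theta_r}{2\pi\ii\,\theta_r^{N-n_r+k_r}(1-\theta_r)}.
\]
\end{corollary}
\begin{proof}
The functions $\phi_j=z^{j-1}/E_N$ form a basis of $V$, and $M_N[\phi]$ is the unit mass at the zero pattern.
Starting from this measure we do the following for $r=1,\ldots,p$. We delete rows until $k_r$ remain,
run the chain $X^{k_r}$ up to time $m_r$, and impose the $r$th constraint.
This is possible because $k_r$ is nonincreasing and $m_r$ is nondecreasing.
By the Markov property, the total mass of the resulting measure is the required probability.

Since $f_r$ is a constant multiple of $z^{-h_r-n_r}E_{n_r}/A_{m_r}$, the operation in Proposition~\ref{prop:constraint}
sends $\varphi/A_{m_r}$ to $(\chi_r\varphi)/A_{m_r}$. By Propositions~\ref{prop:step}, \ref{prop:delete}
and~\ref{prop:constraint}, the resulting measure is thus the stated $\theta$-integral with the determinant replaced by
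\begin{equation}
\label{eq:final}
\prod_{n=1}^NA_{m_p}(b_n)\;M_{k_p}\bigl[(\chi_p\cdots\chi_1\phi)/A_{m_p}\bigr].
\end{equation}
This is a polynomial in the $\theta_r$, so the integral is a finite linear combination of its values.

If $\varphi$ is analytic at $0$, then $E_{n_r}(\chi_r\varphi-\theta_r\varphi)$ is a polynomial.
Hence $P_j=E_N\chi_p\cdots\chi_1\phi_j$ is a polynomial, and $P_j/A_{m_p}$ has bounded Taylor coefficients.
For $k=N$ the function $H(y)$ is the Schur polynomial $\det\{b_i^{y_j+j-1}\}/\det\{b_i^{j-1}\}$, which is summable over $W$.
So with $N$ in place of $k_p$ the measure \eqref{eq:final} is absolutely summable, and by the Cauchy-Binet formula its mass is
\[
\det\{P_j(b_i)\}/\det\{b_i^{j-1}\}.
\]
By Proposition~\ref{prop:delete}, the mass is the same for $k_p$. Finally, $E_N\Pi_b(P_j/E_N)$ is the polynomial of degree
less than $N$ which agrees with $P_j$ at $b_1,\ldots,b_N$. The ratio is therefore the determinant of
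$\Pi_b\chi_p\cdots\chi_1$ on $V$.
\end{proof}

\section{The Fredholm determinant and its limits}
\label{sec:fredholm}
Theorem~\ref{thm:finite} follows on combining Corollary~\ref{cor:finite} with the next identity.

\begin{proposition}
For the functions and contours of Theorem~\ref{thm:finite},
\[
\det\bigl(\Pi_b\chi_p\cdots\chi_1|_V\bigr)=\det(I-K)\prod_{r=1}^p\theta_r^{N-n_r}.
\]
\end{proposition}
\begin{proof}
We first factorize $K$. Let $\cE_r^+$ be the Hardy space $H^2$ of the inside of $\Gamma_r$, and let $\cE_r^-$ be that of the
outside of $\gamma_r$, with functions vanishing at infinity. An element $v$ of
$\cE=\bigoplus_{r=1}^p(\cE_r^+\oplus\cE_r^-)$ is a list of functions $v_r=v_r^++v_r^-$, analytic between $\gamma_r$ and $\Gamma_r$.
For an oriented contour $\gamma$, write
\[
C_\gamma u(z)=\frac1{2\pi\ii}\int_\gamma\frac{u(w)\,dw}{w-z}.
\]
The transforms $C_{\Gamma_r}$ and $C_{\gamma_r}$ make up a bounded operator $C\colon L^2(\Sigma)\to\cE$.
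Put $Jv=\sum_{s=1}^pC_{\gamma_0}(v_s/f_s)$, a function outside $\gamma_0$, and define $B\colon\cE\to L^2(\Sigma)$ by
\[
Bv=\begin{cases}
(1-\theta_r)f_r\bigl(Jv-\sum_{s<r}v_s/f_s\bigr)&\text{on }\Gamma_r,\\[2pt]
(\theta_r^{-1}-1)f_r\sum_{s>r}v_s/f_s&\text{on }\gamma_r.
\end{cases}
\]
Then $K=BC$. By the nesting of the contours, $B$ evaluates $v_s$ only on circles strictly between $\gamma_s$ and $\Gamma_s$.
It is therefore of trace class, and $\det(I-K)=\det(I-CB)$.

Let $V_r$ be the span of the functions $1/(z-b_j)$ with $n_r<j\le N$, and let $\cE_0=\bigoplus_r(\cE_r^+\oplus V_r)$.
For $v\in\cE_0$, the only singularities of $v_s/f_s$ inside $\Gamma_s$ are simple poles at $b_1,\ldots,b_N$.
On the functions that then arise, each $C_{\gamma_r}$ acts as $\Pi_b$ and each $C_{\Gamma_r}$ acts as $1-\Pi_0-\Pi_b$.
In particular $Jv\in V$. Since $f_r$ vanishes at $b_1,\ldots,b_{n_r}$, the space $\cE_0$ is invariant under $CB$.
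The operator induced on $\cE/\cE_0=\bigoplus_r\cE_r^-/V_r$ is nilpotent, because $(CBv)_r^-$ depends only on the $v_s$ with $s>r$.
We may thus compute $\det(I-CB)$ on $\cE_0$.

Define $G\colon V\to\cE_0$ and $S\colon\cE_0\to\cE_0$ by
\begin{align*}
(G\varphi)_r&=(1-\theta_r)(1-\Pi_0)(f_r\varphi),\\
(Sv)_r&=(1-\theta_r)(1-\Pi_0)\Bigl(f_r\sum_{s<r}v_s/f_s\Bigr).
\end{align*}
The vectors $(GJ-S)v$ and $CBv$ have the same components in $\cE_r^+$.
As $f_r$ is analytic at the points $b_j$, the component of $(GJ-S)v$ in $V_r$ is
\[
(1-\theta_r)\,\Pi_b\Bigl(f_r\sum_{s\ge r}v_s/f_s\Bigr)=(1-\theta_r)v_r^-+\theta_r(CBv)_r^-.
\]
Hence $I+S-GJ=\Theta(I-CB)$ on $\cE_0$, where $\Theta$ multiplies $V_r$ by $\theta_r$ and fixes $\cE_r^+$.
The operator $S$ is of trace class and nilpotent, so
\[
\det(I-K)\prod_r\theta_r^{N-n_r}=\det(I+S-GJ)=\det\bigl(I-J(I+S)^{-1}G\bigr),
\]
the last determinant being taken on $V$.

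To identify this operator, take $\varphi\in V$ and set $v=(I+S)^{-1}G\varphi$ and $\varphi_r=\varphi-\sum_{s\le r}v_s/f_s$.
The equation $v=G\varphi-Sv$ reads $v_r=(1-\theta_r)(1-\Pi_0)(f_r\varphi_{r-1})$, that is, $\varphi_r=\chi_r\varphi_{r-1}$.
Consequently $\varphi-Jv=\Pi_b\varphi_p=\Pi_b\chi_p\cdots\chi_1\varphi$.
\end{proof}

We derive Theorem~\ref{thm:limit} in two steps, passing through Brownian last-passage percolation.
Note that \eqref{eq:F} is unaffected by an affine change of the variable $w$. It is also unaffected by multiplying
each $f_r$ by a nonzero constant, since this conjugates $K$. In the following lemma $f_0=1$.

\begin{lemma}
\label{lem:limit}
Suppose that the functions and contours depend on $\varepsilon>0$, and that each contour is parametrized as $w(v)$ on a real interval.
As $\varepsilon\to0$, suppose that the intervals converge, that $w(v)$ and $dw/dv$ converge pointwise to the
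parametrization of a limiting contour and its derivative, and that $f_r(w(v))$ converges pointwise to the nonzero value of a limiting function.
Suppose also that, uniformly for small $\varepsilon$, the derivatives $dw/dv$ are bounded, the distances between the contours are
bounded away from zero, and
\begin{equation}
\label{eq:bound}
\left|\frac{f_r(w(v))}{f_s(w(v))}\right|\le Ce^{-cv^2}\qquad
\begin{cases}\text{on }\Gamma_r&\text{for }0\le s<r\le p,\\ \text{on }\gamma_r&\text{for }0\le r<s\le p,\end{cases}
\end{equation}
with constants $C,c>0$. Then \eqref{eq:F} converges to the same expression for the limiting data, which is absolutely convergent.
\end{lemma}
\begin{proof}
By dominated convergence in the $\zeta$-integral, the kernel converges pointwise.
It satisfies $|K(w(v),w')|\le C'e^{-cv^2}$ uniformly in $w'$ and in $|\theta_r|=1/2$.
Hadamard's inequality bounds the $l\times l$ determinant in the Fredholm series by $l^{l/2}\prod_iC'e^{-cv_i^2}$,
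and dominated convergence applies again.
\end{proof}

Given independent standard Brownian motions $B_1,B_2,\ldots$, define $\cB_k(\tau,n)$ for $k\le n$ as follows.
The sum $\cB_1(\tau,n)+\cdots+\cB_k(\tau,n)$ is the largest total increment collected by $k$ disjoint up-right paths
across the lines $1,\ldots,n$ during $[0,\tau]$. For fixed $\tau>0$ and $n$ these variables are distributed as GUE eigenvalues \cite{Ba},
so their laws have no atoms.

\begin{proposition}
\label{prop:brownian}
Let $0<\tau_1<\cdots<\tau_p$, $k_1\ge\cdots\ge k_p\ge1$, $n_r\ge k_r$ and $\eta_r\in\mathbf R$. Then
\[
\PP\bigl(\cB_{k_r}(\tau_r,n_r)\le\eta_r\text{ for }r=1,\ldots,p\bigr)=\cF(k_1,\ldots,k_p),
\]
where $f_r(u)=u^{n_r}\exp(\tau_ru^2/2-\eta_ru)$. The contours $\gamma_p,\ldots,\gamma_0$ are clockwise circles centred at $0$ with increasing radii,
and $\Gamma_p,\ldots,\Gamma_1$ are upward vertical lines to the right of $\gamma_0$, listed from left to right.
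\end{proposition}
\begin{proof}
We use case A with $a_i=b_j=2^{-1/2}$, so that the weights have mean $1$ and variance $2$. Let
\[
m_r=\lfloor\tau_r/(2\varepsilon^2)\rfloor,\qquad h_r=m_r+\lfloor\eta_r/\varepsilon\rfloor,
\]
and $m_0=0$. By the theorems of Greene and Donsker, as in \cite{Ba}, the variables $\varepsilon(\lambda_{k_r}(m_r,n_r)-m_r)$ converge jointly in law
to $\cB_{k_r}(\tau_r,n_r)$. The left-hand side of \eqref{eq:main} thus converges to the required probability.

On the right-hand side we substitute $z=2^{-1/2}(1+\varepsilon u)$. Up to a constant factor, $f_r$ becomes
\[
u^{n_r}(1-\varepsilon^2u^2)^{-m_r}(1+\varepsilon u)^{-\lfloor\eta_r/\varepsilon\rfloor-n_r},
\]
which converges locally uniformly to the stated function. We keep the circles $\gamma_r$ fixed in the $u$-plane, and there
\eqref{eq:bound} is clear. We approximate the line $\operatorname{Re}u=\delta>0$ by the circle
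\[
1+\varepsilon u=(1+\varepsilon\delta)e^{\ii\varepsilon v},\qquad |v|\le\pi/\varepsilon.
\]
For small $\varepsilon$ these contours are admissible in Theorem~\ref{thm:finite}.
On such a circle $|1+\varepsilon u|$ is constant, $\delta\le|u|\le\delta+2|v|$, and
\[
|1-\varepsilon u|^2=(1-\varepsilon\delta)^2+8(1+\varepsilon\delta)\sin^2(\varepsilon v/2)\ge(1-\varepsilon\delta)^2e^{c\varepsilon^2v^2}
\]
for an absolute constant $c>0$. For $r>s$, the number $\varepsilon^2(m_r-m_s)$ has a positive limit and $f_r/f_s$ converges at $v=0$.
This gives \eqref{eq:bound} on $\Gamma_r$, and Lemma~\ref{lem:limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\varepsilon\to0$ with $\varepsilon^{-3}$ an integer, and set
\begin{gather*}
n_r=\lfloor t_r\varepsilon^{-3}\rfloor+1,\qquad \tau_r=t_r\varepsilon^{-3}+2x_r\varepsilon^{-2},\\
\eta_r=2t_r\varepsilon^{-3}+2x_r\varepsilon^{-2}+h_r\varepsilon^{-1}.
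\end{gather*}
Dauvergne and Zhang \cite[Thms.~1.5 and 1.6]{DZ} prove that multi-path Brownian last-passage values converge to those of $\cL$.
After Brownian scaling, their result gives the joint convergence in law
\[
\varepsilon\bigl(\cB_{k_r}(\tau_r,n_r)-2t_r\varepsilon^{-3}-2x_r\varepsilon^{-2}\bigr)\longrightarrow\cA_{k_r}(x_r,t_r),
\qquad r=1,\ldots,p.
\]
The limiting marginals have no atoms, so the probability in Proposition~\ref{prop:brownian} converges to that in the theorem.

We substitute $u=1+\varepsilon w$ and normalize $f_r$ to equal $1$ at $u=1$. Its logarithm is then
\[
t_r\varepsilon^{-3}\bigl(\log(1+\varepsilon w)-\varepsilon w+\varepsilon^2w^2/2\bigr)+x_rw^2-h_rw+O(\varepsilon)
\]
for bounded $w$, and this converges to $t_rw^3/3+x_rw^2-h_rw$.

It remains to choose the contours and check \eqref{eq:bound}. Fix $0\le s<r\le p$ and write $f=f_r/f_s$.
Let $t,x,n,\tau,\eta$ be the differences of the parameters with indices $r$ and $s$, where those with index $0$ are zero.
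Then $f$ is proportional to $u^n\exp(\tau u^2/2-\eta u)$, and $n,\tau>0$ for small $\varepsilon$.
Let $\delta>\varkappa$, so that $\delta t>|x|$.

We keep each line $\Gamma_r$ fixed in the $w$-plane. For $w=\delta+\ii v$ and $u_0=1+\varepsilon\delta$,
\[
\log\left|\frac{f(u)}{f(u_0)}\right|=\frac n2\log\Bigl(1+\frac{\varepsilon^2v^2}{u_0^2}\Bigr)-\frac{\tau\varepsilon^2v^2}2
\le-\frac{\varepsilon^2}2\Bigl(\tau-\frac n{u_0^2}\Bigr)v^2,
\]
and $\varepsilon^2(\tau-n/u_0^2)\to2(\delta t+x)>0$.

We approximate the downward line $\operatorname{Re}w=-\delta$ by the circle $u=u_0e^{-\ii\varepsilon v}$, $|v|\le\pi/\varepsilon$,
where now $u_0=1-\varepsilon\delta$. On this circle
\begin{align*}
\log\left|\frac{f(u)}{f(u_0)}\right|&=u_0(1-\cos\varepsilon v)\bigl(\eta-\tau u_0(1+\cos\varepsilon v)\bigr)\\
&\ge u_0(1-\cos\varepsilon v)(\eta-2\tau u_0).
\end{align*}
Here $\varepsilon^2(\eta-2\tau u_0)\to2(\delta t-x)>0$ and $1-\cos\varepsilon v\ge2\varepsilon^2v^2/\pi^2$.

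In both cases $f(u_0)$ has a finite nonzero limit. Hence $f$ has a uniform Gaussian bound on the lines and $1/f$ has one
on the circles. This is \eqref{eq:bound}, and Lemma~\ref{lem:limit} completes the proof.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BL} J. Baik and Z. Liu, \emph{Multipoint distribution of periodic TASEP},
J. Amer. Math. Soc. \textbf{32} (2019), 609--674.

\bibitem{Ba} Yu. Baryshnikov, \emph{GUEs and queues},
Probab. Theory Related Fields \textbf{119} (2001), 256--274.

\bibitem{Bo} A. Borodin, \emph{Schur dynamics of the Schur processes},
Adv. Math. \textbf{228} (2011), 2268--2291.

\bibitem{BF} A. Borodin and P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions},
Comm. Math. Phys. \textbf{325} (2014), 603--684.

\bibitem{DOV} D. Dauvergne, J. Ortmann, and B. Vir\'ag, \emph{The directed landscape},
Acta Math. \textbf{229} (2022), 201--285.

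\bibitem{DP} D. Dauvergne and O. S. Pankratz, \emph{Geodesic networks and the disjointness gap in the directed landscape},
arXiv:2602.09859.

\bibitem{DZ} D. Dauvergne and L. Zhang, \emph{Disjoint optimizers and the directed landscape},
Mem. Amer. Math. Soc. \textbf{303} (2024); theorem numbers refer to arXiv:2102.00954.

\bibitem{DW} A. B. Dieker and J. Warren, \emph{Determinantal transition kernels for some interacting particles on the line},
Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{44} (2008), 1162--1172.

\bibitem{FF} P. L. Ferrari and R. Frings, \emph{On the partial connection between random matrices and interacting particle systems},
J. Stat. Phys. \textbf{141} (2010), 613--637.

\bibitem{Gr} C. Greene, \emph{An extension of Schensted's theorem},
Adv. Math. \textbf{14} (1974), 254--265.

\bibitem{Jo03} K. Johansson, \emph{Discrete polynuclear growth and determinantal processes},
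Comm. Math. Phys. \textbf{242} (2003), 277--329.

\bibitem{Jo10} K. Johansson, \emph{A multi-dimensional Markov chain and the Meixner ensemble},
Ark. Mat. \textbf{48} (2010), 79--95.

\bibitem{Jo17} K. Johansson, \emph{Two time distribution in Brownian directed percolation},
Comm. Math. Phys. \textbf{351} (2017), 441--492.

\bibitem{Jo19} K. Johansson, \emph{The two-time distribution in geometric last-passage percolation},
Probab. Theory Related Fields \textbf{175} (2019), 849--895.

\bibitem{JR21} K. Johansson and M. Rahman, \emph{Multi-time distribution in discrete polynuclear growth},
Comm. Pure Appl. Math. \textbf{74} (2021), 2561--2627.

\bibitem{JR22} K. Johansson and M. Rahman, \emph{On inhomogeneous polynuclear growth},
Ann. Probab. \textbf{50} (2022), 559--590.

\bibitem{Kr} C. Krattenthaler, \emph{Growth diagrams, and increasing and decreasing chains in fillings of Ferrers shapes},
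Adv. in Appl. Math. \textbf{37} (2006), 404--431.

\bibitem{Liu} Z. Liu, \emph{Multipoint distribution of TASEP},
Ann. Probab. \textbf{50} (2022), 1255--1321.

\bibitem{OC} N. O'Connell, \emph{Conditioned random walks and the RSK correspondence},
J. Phys. A \textbf{36} (2003), 3049--3066.

\bibitem{OR} A. Okounkov and N. Reshetikhin, \emph{Correlation function of Schur process with application to local geometry
of a random 3-dimensional Young diagram}, J. Amer. Math. Soc. \textbf{16} (2003), 581--603.

\bibitem{PS} M. Pr\"ahofer and H. Spohn, \emph{Scale invariance of the PNG droplet and the Airy process},
J. Stat. Phys. \textbf{108} (2002), 1071--1106.

\bibitem{RP} L. C. G. Rogers and J. W. Pitman, \emph{Markov functions},
Ann. Probab. \textbf{9} (1981), 573--582.

\bibitem{Wa} J. Warren, \emph{Dyson's Brownian motions, intertwining and interlacing},
Electron. J. Probab. \textbf{12} (2007), 573--590.

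\bibitem{WW} J. Warren and P. Windridge, \emph{Some examples of dynamics for Gelfand-Tsetlin patterns},
Electron. J. Probab. \textbf{14} (2009), 1745--1769.

\end{thebibliography}
}

\end{document}
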